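# One direction suffices: an infinitesimal closing lemma for CAT(0) groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let a group Γ act geometrically on a proper, geodesically complete CAT(0) space X. We prove that every tangent direction at every point of X is the direction of a geodesic line that is nonwandering modulo Γ. Consequently, if a single direction is not tangent to a line bounding a flat half-plane, then Γ contains a rank one isometry, and so is virtually cyclic or acylindrically hyperbolic. Genevois and Stocker obtained this conclusion from a CAT(−1) open set. We also prove the duality condition, and hence the Closing Lemma of Ballmann and Buyalo, when geodesics do not branch, and when X contains one Riemannian open set with transitive holonomy.

## 1. Introduction

Throughout, X is a proper, geodesically complete CAT(0) space with more than one point, and Γ acts on X properly discontinuously and cocompactly by isometries.

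A *line* is a unit speed geodesic $c:\mathbb R\to X$. It has *rank one* if it does not bound a flat half-plane. An isometry has rank one if it has a rank one axis. Two points $\xi,\eta\in\partial X$ are *dual* if $g_jo\to\xi$ and $g_j^{-1}o\to\eta$ for some sequence $g_j\in\Gamma$, where $o\in X$ is any base point. The *duality condition* says that the endpoints of every line are dual. Equivalently, every line is nonwandering modulo Γ [Ba, III.1].

### Previous results

Genevois and Stocker [GS] proved that if some point of X has a CAT(−1) neighbourhood, then Γ is virtually cyclic or acylindrically hyperbolic.

A stronger criterion follows from Ballmann and Buyalo [BBu, Proposition 1.10]. They show that Γ contains a rank one isometry if every point of $\partial X$ is at Tits distance greater than π from some other point. It therefore suffices that *all* lines through some point have rank one.

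The *Closing Lemma*, conjectured in [BBu], predicts that one rank one line suffices. It is known in the following cases:

- under the duality condition, and so for smooth manifolds [Ba];
- for piecewise smooth 2-complexes [BBr1], with rank rigidity also known for piecewise Euclidean 3-complexes [BBr2];
- for cube complexes [CS];
- for spaces without 3-flats [St1];
- when the Tits diameter exceeds $3π/2$ [PS], a bound refined in [GuS].

Whether the duality condition always holds is an open question of Ballmann [Ba, III.1]; see also [St2]. For manifolds it follows from the invariance of the Liouville measure. Ballmann and Brin [BBr1] constructed such a measure for piecewise smooth polyhedra.

### New results

Let $\Sigma_x$ be the space of directions at x. For a geodesic c, write $c^+(t),c^-(t)\in\Sigma_{c(t)}$ for its forward and backward directions.

**Theorem A.** *Suppose there are a point x and one direction $v\in\Sigma_x$ such that no line c with $c^+(0)=v$ bounds a flat half-plane. Then Γ contains a rank one isometry. In particular, Γ is virtually cyclic or acylindrically hyperbolic.*

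Thus a hypothesis on all directions at a point is replaced by the same hypothesis on one direction. There is no restriction on dimension, on flats or on singularities. Theorem A follows from an unconditional statement.

**Theorem B.** *For every $x\in X$ and every $v\in\Sigma_x$ there is a line c with $c^+(0)=v$ whose endpoints are dual.*

By a *Riemannian patch* we mean a nonempty connected open subset of X that is locally isometric to a smooth Riemannian manifold. The rest of X may be arbitrarily singular.

**Corollary C.** *Suppose a Riemannian patch contains a geodesic segment with no nonzero perpendicular parallel Jacobi field. Then Γ contains a rank one isometry. In particular, it suffices that, for one unit vector v in the patch, all planes containing v have negative curvature.*

These hypotheses are strictly weaker than those of the earlier local criteria. For instance, in the universal cover of Gromov's graph manifold every point lies on a line bounding a flat half-plane, yet Corollary C applies.

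**Theorem D.** *The duality condition, and hence the Closing Lemma, holds in each of the following cases.*

1. *There is a point x such that distinct rays from x have distinct directions. This includes all X in which geodesics do not branch.*
2. *X contains a Riemannian patch U and a point $x\in U$ such that, for every $v\in T_xU$, the vector $-v$ lies in the closure of the orbit of v under the holonomy group of U.*

By the Berger–Simons theorem, case 2 applies whenever some patch of dimension at least two has irreducible restricted holonomy and is not locally symmetric. Together with [St2, Theorem D], Theorem D gives rank rigidity in both cases, provided X contains a Γ-periodic Morse flat.

We do not prove the Closing Lemma in general. The line in Theorem B is tangent to a prescribed geodesic, but may branch away from it.

### Method

Closed invariant subsets of $\partial X$ define functions that are monotone along geodesics. They are modelled on the first integrals in the smooth rank rigidity theory of Ballmann and Eberlein; see [Ba, Chapter IV]. If they are all constant along a line, its endpoints are dual (§2).

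To prove constancy along enough lines, we integrate over a rectifiable cross-section. This extends the flux measure of [BBr1] beyond polyhedra. It uses the structure theory of Lytchak and Nagano (§3) and a reciprocity formula that replaces Liouville's theorem (§4). Parts of X of different dimensions are treated by descending induction (§5).

## 2. Balanced lines

Write $\overrightarrow{xy}\in\Sigma_x$ for the direction of $[x,y]$. Angles take values in $[0,\pi]$. Recall that two geodesics meeting at angle π concatenate to a geodesic.

Let $b_\xi$ be the Busemann function of ξ. For a nonempty closed Γ-invariant set $A\subset\partial X$, put
$$\rho_A(x,y)=\max_{\xi\in A}\big(b_\xi(x)-b_\xi(y)\big).$$
This function is Γ-invariant and 1-Lipschitz in each variable. It depends continuously on A in the Hausdorff topology. Fix a countable dense family $\mathcal A$ of such sets A.

For a geodesic c and $a<b$, put
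$$s_c(a,b)=\frac{\rho_A(c(a),c(b))}{b-a}.$$
Busemann functions are convex, so $s_c$ is nonincreasing in each variable. For $v=c^+(0)$ we may therefore define
$$\operatorname{Out}_A(v)=\lim_{t\downarrow0}\frac{\rho_A(c(0),c(t))}{t},\qquad \operatorname{In}_A(v)=\lim_{t\downarrow0}\frac{\rho_A(c(t),c(0))}{t}.$$
These numbers lie in $[-1,1]$. They depend only on v, since geodesics with the same direction are $o(t)$ apart at time t. We often omit A. Monotonicity gives
$$\operatorname{Out}(c^+(a))\ge s_c(a',b')\ge \operatorname{In}(c^-(b))\qquad(a\le a'<b'\le b),\tag{1}$$
$$\operatorname{In}(u)\ge\operatorname{Out}(v)\qquad\text{if }\angle(u,v)=\pi.\tag{2}$$

Call a pair of directions $u,v$ *tight* if
$$\operatorname{In}_A(u)=\operatorname{Out}_A(v)\quad\text{and}\quad\operatorname{In}_A(v)=\operatorname{Out}_A(u)\qquad\text{for all }A\in\mathcal A.$$
A segment $[x,y]$ is *tight* if the pair $\overrightarrow{xy},\overrightarrow{yx}$ is tight. A *junction* is a pair of directions at one point making angle π. A line is *balanced* if, for every A, the function $s_c$ is constant for each of the two orientations of the line.

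The following facts are immediate from (1), (2) and the continuity of ρ.

**Lemma 2.1.**

- (a) *Joining finitely many tight segments at tight junctions gives a tight segment.*
- (b) *All subsegments and all junctions $c^-(t),c^+(t)$ of a balanced line are tight.*
- (c) *A line that is a limit of tight segments, with domains exhausting ℝ, is balanced. In particular, limits of balanced lines are balanced.*

**Lemma 2.2.** *The endpoints of a balanced line are dual.*

*Proof.* Let c be balanced, and let A be the set of points dual to $c(-\infty)$. This set is closed and Γ-invariant.

By cocompactness there are $t_j\to\infty$ and $g_j\in\Gamma$ such that the lines $g_jc(\,\cdot-t_j)$ converge to a line $c'$. Then $g_j^{-1}o\to c(-\infty)$ and $g_jc(0)\to c'(\infty)$. Hence $c'(\infty)\in A$. For this set A,
$$\lim_j s_c(-t_j,1-t_j)=s_{c'}(0,1)=1,$$
so $s_c\equiv1$.

Thus for each $t>0$ there is $\xi_t\in A$ whose Busemann function decreases at unit speed along $c|_{[0,t]}$. The ray from $c(0)$ to $\xi_t$ therefore begins with $c|_{[0,t]}$. So $\xi_t\to c(\infty)$, and $c(\infty)\in A$. ∎

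## 3. Local structure

Let $T_z$ be the tangent cone at z, and let $E_z$ be its maximal Euclidean factor. Let $M^k$ be the set of points with a neighbourhood bi-Lipschitz equivalent to an open subset of $\mathbb R^k$. The sets $M^k$ are open, disjoint and Γ-invariant. Put $\partial M^k=\overline{M^k}\setminus M^k$.

A set is *m-rectifiable* if, up to an $\mathcal H^m$-null set, it is a countable union of bi-Lipschitz images of compact subsets of $\mathbb R^m$.

We use the following results of Lytchak and Nagano [LN].

- **(F1)** $\Sigma_z$ is compact, and the map $\log_z:X\to T_z$ is 1-Lipschitz and onto. As $t\to0$, the maps $t^{-1}\log_z$ realise the pointed Gromov–Hausdorff convergence $(X,d/t,z)\to(T_z,0)$. See [LN, §5].
- **(F2)** X has finite dimension, and $\bigcup_{k=1}^{\dim X}M^k$ is dense. Bounded subsets of $M^k$ have finite $\mathcal H^k$-measure, and $T_z\cong\mathbb R^k$ for $\mathcal H^k$-almost every $z\in M^k$. See [LN, Theorems 1.1–1.4].
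- **(F3)** Bounded subsets of $\partial M^k$ have finite $\mathcal H^{k-1}$-measure. This is the quantitative form of [LN, Theorem 1.2], proved in [LN, §§10–11].
- **(F4)** The set $\{z:\dim E_z<k\}$ is $(k-1)$-rectifiable. See [LN, Theorem 1.6].

The manifold called $M^k$ in [LN] is an open dense subset of ours, of full measure, so these statements carry over.

The first lemma is a version of the strainer arguments of [LN].

**Lemma 3.1.** *Let $H\subset T_z$ be a convex set isometric to $\mathbb R^k$ or to a closed half-space of $\mathbb R^k$, and let y lie in its relative interior. Let $q_1,\dots,q_k\in H\cap E_z$ be such that the vectors $y-q_i$ are linearly independent. Put*
$$F=\big(d(q_i,\cdot)^2\big)_{i=1}^k:T_z\to\mathbb R^k.$$
*Let $t_j\to0$, let $X_j=(X,d/t_j)$, and suppose that $t_j^{-1}\log_z y_j\to y$.*

- (a) *Suppose H is a neighbourhood of y in $T_z$, and let $0<\eta<1/2$. Then there is $r>0$ such that, for large j, the ball $B(y_j,r)\subset X_j$ maps onto an open subset of $\mathbb R^k$ by a map changing distances by factors in $[1-\eta,1+\eta]$. In particular, $y_j\in M^k$.*
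- (b) *Suppose y is not isolated in $F^{-1}(F(y))$. Then $y_j\notin\overline{M^1\cup\dots\cup M^k}$ for large j.*

*Proof.* Every point of $E_z$ is a vertex of the cone $T_z$. So along any geodesic, each component of F has the form $t^2+\alpha t+\beta$. The differential L of $F|_H$ at y is invertible.

Choose points of $X_j$ converging to the $q_i$, and let $F_j:X_j\to\mathbb R^k$ be given by the squared distances to them. If convex functions converge to a differentiable function, their one-sided derivatives converge locally uniformly. Hence:

> (∗) If lines $\gamma_j$ in $X_j$ converge to a line γ in $T_z$, then the one-sided derivatives of $F_j\circ\gamma_j$ converge locally uniformly to $(F\circ\gamma)'$.

Every segment extends to a line. So (∗) applies, after passing to a subsequence, to any bounded sequence of segments.

(a) Put $G_j=L^{-1}F_j$. For small r and large j, the following hold.

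- (i) Along any segment in $B(y_j,r)$, the right derivative of $G_j$ stays within η of some fixed unit vector.
- (ii) For every $p\in B(y_j,r)$ and every unit vector w, there is a geodesic from p along which the initial derivative of $G_j$ is within η of w.

Indeed, otherwise we have counterexamples with $r\to0$ and $j\to\infty$. For (i), the extended segments subconverge to a line through y. Near y this line lies in H, contradicting (∗). For (ii), we may assume that the vectors converge to some w. Apply (∗) to geodesics aimed at points converging to $y+\delta w\in H$, for a fixed small $\delta>0$.

Integrating (i) gives the distance bounds. To see that $G_j$ is open, let $\bar B(p,\delta)\subset B(y_j,r)$ and $|a-G_j(p)|<\delta/4$. By the distance bounds, $|G_j-a|$ attains its minimum over $\bar B(p,\delta)$ in the open ball. By (ii), that minimum is zero.

(b) Suppose not. By (F2), after passing to a subsequence and moving $y_j$ slightly, we may assume $T_{y_j}\cong\mathbb R^l$ for a fixed $l\le k$. By the first variation formula, the directional derivative of $F_j$ at $y_j$ is a linear map $D_j:\mathbb R^l\to\mathbb R^k$. We may assume $D_j\to D$.

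By (∗), for each $y'\ne y$, the initial derivative of F along $[y,y']$ equals $Dv$ for some unit vector v. Taking $y'\in H$ shows that D is onto, hence invertible.

Now take $y'$ with $F(y')=F(y)$ and $d(y,y')=\delta$. Each component of F along $[y,y']$ has the form $t^2-\delta t+\beta$, so $|Dv|=\delta\sqrt k$. Since δ can be arbitrarily small, this contradicts invertibility. ∎

Suppose that $T_z=P\times C(\Lambda)$, where $P\cong\mathbb R^{k-1}$ and $C(\Lambda)$ is the cone over the set Λ of directions orthogonal to P. For $\tau\in P$ with $|\tau|<1$ and $e\in\Lambda$, write
$$(\tau,e)=\tau+\sqrt{1-|\tau|^2}\,e\in\Sigma_z.$$
The directions at angle π from $(\tau,e)$ are exactly the $(-\tau,e')$ with $\angle(e,e')=\pi$. Since Λ is CAT(1), an isolated point of Λ makes angle π with every other point of Λ. When $k=1$, we give $P=\{0\}$ measure one.

**Lemma 3.2.**

- (a) *$\partial M^k$ is $(k-1)$-rectifiable.*
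- (b) *Let $T_z=P\times C(\Lambda)$ as above. Suppose $y_j\to z$, $y_j\neq z$ and $\overrightarrow{zy_j}\to(\tau,e)$. If e is isolated in Λ, then $y_j\in M^k$ for large j. Otherwise $y_j\notin\overline{M^1\cup\dots\cup M^k}$ for large j.*

*Proof.* (a) By (F4), it suffices to show that $\dim E_z<k$ for $z\in\partial M^k$. Suppose instead that $T_z=H\times C$ with $H=\mathbb R^k$. Apply Lemma 3.1 with $y=0$, $y_j=z$ and a basis $q_i$ of H.

If C is a point, we get $z\in M^k$. Otherwise, for $w\in C$ near the vertex, the equations $|x-q_i|^2+|w|^2=|q_i|^2$ have a solution $x\in H$ near 0, by the inverse function theorem. We then get $z\notin\overline{M^k}$. Both conclusions are contradictions.

(b) Apply Lemma 3.1 with $t_j=d(z,y_j)$, $y=(\tau,e)$, $H=P\times[0,\infty)e$, and affinely independent points $q_1,\dots,q_k\in P$. If e is isolated, H is a neighbourhood of y. If not, use that $F(\tau,e')=F(\tau,e)$ for all $e'\in\Lambda$. ∎

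The next lemma says that almost all geodesics branch only outside $M^k$. The use of duality in its proof follows an idea from the theory of CAT(0) manifolds [Th].

**Lemma 3.3.** *Let $T_z=P\times C(\Lambda)$ as above, and let $e\in\Lambda$ be isolated. For almost every τ there is $t_0\in(0,\infty]$ such that all rays from z with direction $(\tau,e)$ coincide up to time $t_0$ and, if $t_0<\infty$, their common point at time $t_0$ is not in $M^k$.*

*Proof.* Put $S(\tau,t)=\log_z^{-1}(t(\tau,e))$. This set is nonempty. By geodesic completeness, its cardinality is nondecreasing in t. We use the inequality
$$\int \#\big(f^{-1}(w)\cap B\big)\,d\mathcal H^k(w)\le\mathcal H^k(B),\tag{3}$$
valid for 1-Lipschitz maps f and Borel sets B [Fe, 2.10.11].

*No branching at time zero.* Suppose the Borel set $Z=\{\tau:\#S(\tau,t)\ge2\text{ for all }t>0\}$ has positive measure. Let τ be a density point of Z, and put $u=(\tau,e)$. Then u is a density point of the cone $\{t(\tau',e):\tau'\in Z,\ t>0\}$ in $H=P\times[0,\infty)e$.

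Choose $t_j\to0$ and $y_j\in S(\tau,t_j)$. Given η, take r as in Lemma 3.1(a). Shrink r so that $B(u,r)$ is a Euclidean ball in H and the cone fills a proportion at least $1-\eta$ of $B(u,(1-\eta)r)$. By (F1), for large j the preimage of this last ball under $t_j^{-1}\log_z$ lies in $B(y_j,r)\subset X_j$. Writing $\omega_k$ for the volume of the unit ball, (3) gives
$$2(1-\eta)^{k+1}\omega_kr^k\le\mathcal H^k(B(y_j,r))\le\Big(\frac{1+\eta}{1-\eta}\Big)^k\omega_kr^k.$$
This is false for small η. So Z is null.

*No later branching in $M^k$.* By (3), (F2) and Fubini's theorem, for almost every τ the set $S(\tau,t)\cap M^k$ is finite for almost every t. Fix such a $\tau\notin Z$. Let $t_0>0$ be the largest time up to which the rays coincide. Suppose that $t_0<\infty$ and that their common point $y_0$ at that time lies in $M^k$.

Choose $r>0$ such that $\bar B(y_0,r)\subset M^k$ and $S(\tau,t_0+r)$ is finite. This set has $p\ge2$ elements. Put $B=B(y_0,r)$, choose $x\in B\cap[z,y_0)$, and let
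$$Y=\{y\in B:y_0\in[x,y]\}.$$
The set Y is closed in B. By geodesic completeness, it is the union of the segments from $y_0$ to the p points of $S(\tau,t_0+r)$, with those points removed. So Y is a finite tree with p leaves deleted, and
$$H^1_c(Y;\mathbb Z/2)\cong(\mathbb Z/2)^{p-1}.$$

On the other hand, B and $B\setminus Y$ are both star-shaped about x, hence contractible. Poincaré–Alexander duality in the k-manifold B gives
$$H^1_c(Y;\mathbb Z/2)\cong H_{k-1}(B,B\setminus Y;\mathbb Z/2)=0.$$
This contradicts $p\ge2$. ∎

## 4. A reciprocity formula

On a tangent cone, write $\langle v,w\rangle=|v||w|\cos\angle(v,w)$.

**Lemma 4.1.** *Let $K\subset\mathbb R^m$ be compact, and let $\varphi:K\to X$ be bi-Lipschitz. For almost every $s\in K$, with $z=\varphi(s)$, there is an injective linear map $L_s:\mathbb R^m\to E_z$ such that*
$$d\big(\log_z\varphi(s'),L_s(s'-s)\big)=o(|s'-s|)\qquad(s'\in K).$$
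*For every $y\ne z$, the function $d(\varphi(\cdot),y)$ then has differential $h\mapsto-\langle L_sh,\overrightarrow{zy}\rangle$ at s.*

*Proof.* Fix a countable dense set $Q\subset X$. Almost every s is a density point of K at which $d(\varphi(\cdot),y)$ is differentiable for every $y\in Q$. Fix such an s.

By (F1), as $t\to0$ the maps $h\mapsto t^{-1}\log_z\varphi(s+th)$ subconverge to a bi-Lipschitz map $L:\mathbb R^m\to T_z$. By first variation, $-\langle L(\cdot),\overrightarrow{zy}\rangle$ is the differential of $d(\varphi(\cdot),y)$ for each $y\in Q\setminus\{z\}$. These directions are dense in $\Sigma_z$. So for every $v\in\Sigma_z$, the function $\langle L(\cdot),v\rangle$ is linear and independent of the subsequence.

In particular, $\langle L(h),v\rangle+\langle L(-h),v\rangle=0$ for all v. For $h\neq0$, it follows that $|L(h)|=|L(-h)|$ and that $\angle(L(h),v)+\angle(v,L(-h))=\pi$ for all v. Thus the directions of $L(\pm h)$ are suspension points of $\Sigma_z$, and $L(h)\in E_z$.

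Testing against $v\in E_z$ now shows that L is linear and independent of the subsequence. The last assertion follows from first variation. ∎

Let $W\subset X$ be a closed m-rectifiable set. At $\mathcal H^m$-almost every $z\in W$, Lemma 4.1 gives a tangent plane $P_z=L_s(\mathbb R^m)\subset E_z$. Considering density points of chart overlaps shows that, almost everywhere, $P_z$ is independent of the chart. In a chart, $\mathcal H^m=|\det L_s|\,ds$ by the area formula [Ki].

For $y\ne z$, let $\tau_z(y)$ be the $P_z$-component of $\overrightarrow{zy}$. The map $\tau_z$ is locally Lipschitz on $X\setminus\{z\}$. Define a measure μ on pairs of distinct points of W by
$$\int f\,d\mu=\int_W\int_{P_z}\ \sum_{\substack{z'\in W\setminus\{z\}\\ \tau_z(z')=\tau}}f(z,z')\ d\tau\,d\mathcal H^m(z).$$

**Proposition 4.2.** *The measure μ is invariant under $(z,z')\mapsto(z',z)$.*

*Proof.* For $m=0$, μ is counting measure. Let $m\ge1$. Pairs with either entry in a given $\mathcal H^m$-null set form a μ-null set, because $\tau_z$ is locally Lipschitz. It therefore suffices to consider two charts $\varphi:K\to W$ and $\varphi':K'\to W$ with disjoint compact images.

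Put $D(s,s')=d(\varphi(s),\varphi'(s'))$. Reshetnyak's quadrilateral inequality in CAT(0) spaces states that
$$|d(x,y)^2-d(x',y)^2-d(x,y')^2+d(x',y')^2|\le2\,d(x,x')\,d(y,y').$$
Since D is Lipschitz, bounded, and bounded away from zero, it follows that
$$|D(s_1,s_1')-D(s_2,s_1')-D(s_1,s_2')+D(s_2,s_2')|\le C|s_1-s_2||s_1'-s_2'|.\tag{4}$$

Apply Whitney's extension operator in each variable. This operator is linear and bounded for the Lipschitz seminorm. So we obtain a Lipschitz extension of D to $\mathbb R^m\times\mathbb R^m$ that satisfies (4) with a larger constant.

Apply Rademacher's theorem to $D(\cdot,s')$ for a countable dense set of $s'$, and then use (4). We find that for almost every s, the gradient $\nabla_sD(s,s')$ exists for all $s'$ and is Lipschitz in $s'$. The same holds with the variables exchanged. Both iterated derivatives represent the distributional mixed derivative of D. Hence
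$$|\det\partial_{s'}\nabla_sD|=|\det\partial_s\nabla_{s'}D|\quad\text{almost everywhere.}\tag{5}$$

For almost every $s\in K$ and all $s'\in K'$, Lemma 4.1 gives
$$\nabla_sD(s,s')=-L_s^*\,\tau_{\varphi(s)}(\varphi'(s')).$$
The substitution $p=-L_s^*\tau$ turns $d\tau\,d\mathcal H^m$ into $dp\,ds$. The area formula for $s'\mapsto\nabla_sD(s,s')$ then shows that, in these charts,
$$d\mu=|\det\partial_{s'}\nabla_sD|\,ds'\,ds.$$
The claim follows from (5). ∎

## 5. Proof of Theorem B

We first record a way to prescribe the direction of a limit line.

**Lemma 5.1.** *Suppose $y_j\to z$, $y_j\ne z$ and $\overrightarrow{zy_j}\to v$. Let $c_j$ be lines with $c_j(0)=y_j$ and $\angle(c_j^+(0),\overrightarrow{y_jz})=\pi$. Then every subsequential limit c of $(c_j)$ satisfies $c^+(0)=v$.*

*Proof.* The segment $[z,y_j]$ followed by $c_j|_{[0,\infty)}$ is a geodesic. So the direction from z to $c_j(1)$ is $\overrightarrow{zy_j}$. Now use the continuity of $\log_z$. ∎

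Put $Y_k=X\setminus\bigcup_{l<k}M^l$. This is a closed set containing $\overline{M^k}$. Let $G_k$ be the set of $x\in M^k$ such that every direction at x is the direction of a balanced line contained in $Y_k$.

**Proposition 5.2.** *$G_k$ is dense in $M^k$ for every k.*

Theorem B follows from this. Indeed, $\bigcup_kG_k$ is then dense in X by (F2). Given $v\in\Sigma_x$, choose $y_j\in\bigcup_kG_k$ with $y_j\to x$ and $\overrightarrow{xy_j}\to v$. Lemmas 5.1 and 2.1(c) give a balanced line with direction v. Its endpoints are dual by Lemma 2.2.

*Proof of Proposition 5.2.* We use descending induction on k. The statement is vacuous for $k>\dim X$. Assume it holds for all $l>k$, and let $V\subset M^k$ be an open ball. We will find a point of $G_k$ in V.

**Step 1: a cross-section.** Choose $p\in X$ with $d(p,V)>\operatorname{diam}(X/\Gamma)$, and let $S_r$ be the sphere of radius r about p. Apply (F2), the coarea inequality, and the coarea formula in bi-Lipschitz charts [Fe, 2.10.25, §3.2]. For almost every r, they show that $S_r\cap M^k$ is $(k-1)$-rectifiable, has finite $\mathcal H^{k-1}$-measure, and has $T_z\cong\mathbb R^k$ at $\mathcal H^{k-1}$-almost every point.

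Since $d(p,\cdot)$ is not constant on V, we can choose such an r with $\mathcal H^{k-1}(S_r\cap V)>0$. Put
$$W=\partial M^k\cup\Gamma(S_r\cap M^k),\qquad U=M^k\setminus W.$$
The set W is closed and Γ-invariant. By (F3) and Lemma 3.2(a), it is $(k-1)$-rectifiable and has locally finite measure. The set U is open, and its boundary lies in W. The translates of $B(p,r)$ cover X, so U contains no segment of length $2r$.

For almost every $z\in W$, §4 gives a splitting $T_z=P_z\times C(\Lambda_z)$. Let $n(z)$ be the number of isolated points of $\Lambda_z$. Unit segments in these directions have endpoints at mutual distance 2. So n is bounded, by properness and cocompactness.

Let Φ be the set of directions $(\tau,e)$ at such points z, with $|\tau|<1$ and e isolated in $\Lambda_z$. Give Φ the Γ-invariant measure λ defined by
$$\int f\,d\lambda=\int_W\int_{|\tau|<1}\sum_e f(\tau,e)\,d\tau\,d\mathcal H^{k-1}(z).$$
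Here and below, $\sum_e$ runs over the isolated points of $\Lambda_z$.

**Step 2: the return map.** Let $\mathcal P$ be the Borel set of pairs of distinct points $z,z'\in W$ whose open segment lies in U.

Consider a ray with direction $u\in\Phi$ at z. By Lemma 3.2(b), it lies in $M^k$ for small positive times. The family of spheres $gS_r$ is locally finite, and the ray meets each sphere at most twice. So the ray lies in U for small positive times, and then returns to W for the first time at some time $\ell(u)\in(0,2r]$. By Lemma 3.3, for almost every τ this initial segment does not depend on the ray.

Conversely, if $(z,z')\in\mathcal P$ and $|\tau_z(z')|<1$, then $\overrightarrow{zz'}\in\Phi$ by Lemma 3.2(b). The pairs with $|\tau_z(z')|=1$ form a μ-null set.

Thus $(z,z')\mapsto\overrightarrow{zz'}$ identifies $(\mathcal P,\mu)$ with $(\Phi,\lambda)$, up to null sets. We use this identification to define the measurable structure on Φ. The functions In and Out are measurable, being pointwise limits of continuous functions of $(z,z')$. By Proposition 4.2,
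$$R:\overrightarrow{zz'}\longmapsto\overrightarrow{z'z}$$
is a Γ-equivariant, λ-preserving involution, defined almost everywhere.

Choose a continuous, compactly supported function $\chi\ge0$ on X with $\sum_{g\in\Gamma}\chi(gx)=1$ for all x. For bounded, measurable, Γ-invariant f on Φ, put
$$I(f)=\int\chi(z)f\,d\lambda .$$
This is finite by Step 1. If $f\ge0$ and $I(f)=0$, then $f=0$ almost everywhere.

Inserting $\sum_g\chi(gz')=1$ and using invariance shows that $\chi(z)$ can be replaced by $\chi(z')$ in this integral. Consequently,
$$I(f\circ R)=I(f).\tag{6}$$

**Step 3: an inequality on the cross-section.** We claim that, for every A, every z as in Step 1, and every τ with $|\tau|<1$,
$$\sum_e\operatorname{In}(-\tau,e)\ \ge\ \sum_e\operatorname{Out}(\tau,e).\tag{7}$$

If $n(z)=0$, there is nothing to prove. If $n(z)\ge2$, then (2) gives
$$\operatorname{In}(-\tau,e)\ge\operatorname{Out}(\tau,e')\qquad(e\ne e').\tag{8}$$
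Summing over ordered pairs of distinct isolated points proves (7).

Suppose $n(z)=1$, and let e be the isolated point. By geodesic completeness, $\Lambda_z$ contains another point a, which is not isolated. Choose $y_j\in\bigcup_lM^l$ with $y_j\to z$ and $\overrightarrow{zy_j}\to(\tau,a)$. By Lemma 3.2(b), these points eventually lie in $\bigcup_{l>k}M^l$. By induction, we may move them slightly into $\bigcup_{l>k}G_l$.

Lemma 5.1 now gives a balanced line $c\subset Y_{k+1}$ with $c^+(0)=(\tau,a)$. Write $c^-(0)=(-\tau,a')$. Then $a'\ne e$, since otherwise c would enter $M^k$ by Lemma 3.2(b). So e makes angle π with both a and $a'$. By (2) and Lemma 2.1(b),
$$\begin{aligned}\operatorname{In}(-\tau,e)&\ge\operatorname{Out}(\tau,a)=\operatorname{In}(-\tau,a')\ge\operatorname{Out}(\tau,e),\\ \operatorname{In}(\tau,e)&\ge\operatorname{Out}(-\tau,a')=\operatorname{In}(\tau,a)\ge\operatorname{Out}(-\tau,e).\end{aligned}\tag{9}$$
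This proves (7).

**Step 4: equality.** By (1), we have $\operatorname{Out}\ge\operatorname{In}\circ R$. Together with (6) and (7), this gives
$$I(\operatorname{Out})\ge I(\operatorname{In}\circ R)=I(\operatorname{In})\ge I(\operatorname{Out}).$$
Hence $\operatorname{Out}=\operatorname{In}\circ R$ almost everywhere, and (7) is an equality for almost every $(z,\tau)$.

The family $\mathcal A$ is countable, and both R and $\tau\mapsto-\tau$ preserve null sets. We conclude:

- (i) For almost every $u=\overrightarrow{zz'}\in\Phi$, the segment $[z,z']$ is tight.
- (ii) For almost every $(z,\tau)$ with $n(z)\ge2$, all junctions $(-\tau,e),(\tau,e')$ with $e\ne e'$ isolated are tight. This is equality in (8), for τ and for $-\tau$.
- (iii) For almost every $(z,\tau)$ with $n(z)=1$, the direction $(-\tau,e)$ forms a tight junction with the direction $c^+(0)$ of a balanced line $c\subset Y_{k+1}$. This is equality in (9).

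**Step 5: continuation to a line.** It remains to show that these tight segments can be continued for infinite length.

For $u=\overrightarrow{zz'}\in\Phi$, write $Ru=(-\tau,e)\in\Sigma_{z'}$. If $n(z')\ge2$, call the directions $(\tau,e')\in\Phi$ at $z'$ with $e'\ne e$ the *successors* of u. If $n(z')=1$, call u *terminal*.

The directions having a successor in a given null set form a null set. So after deleting a Γ-invariant null set, we may assume that Φ is closed under R and under taking successors, and that (i)–(iii) apply at every step.

A finite chain of successors defines a tight segment in $\overline{M^k}$, by Lemma 2.1(a). If its last direction is terminal, then (iii) extends it to arbitrarily long tight segments in $Y_k$.

Put $\theta(u)=\infty$ if some chain starting at u reaches a terminal direction. Otherwise, let $\theta(u)$ be the supremum of the total lengths of the chains starting at u. The function $f=\exp(-\theta)$ is measurable, bounded and Γ-invariant. Define $\hat f$ on Φ by
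$$\hat f(-\tau,e)=\frac1{n-1}\sum_{e'\ne e}f(\tau,e')\quad\text{where }n\ge2,\qquad \hat f=0\quad\text{where }n=1.$$
Then $I(\hat f)\le I(f)$.

For every successor $u'$ of u, we have $\theta(u)\ge\ell(u)+\theta(u')$. Also, f vanishes at terminal directions. Hence $\exp(\ell)f\le\hat f\circ R$, and (6) gives
$$I(\exp(\ell)f)\le I(\hat f)\le I(f).$$
Since $\ell>0$, it follows that $f=0$ almost everywhere.

So for almost every $u=\overrightarrow{zz'}$, we have $\theta(u)=\theta(Ru)=\infty$. The segment $[z,z']$ therefore has tight extensions in $Y_k$ that are arbitrarily long at both ends. By Arzelà–Ascoli and Lemma 2.1(c), u is the direction of a balanced line in $Y_k$.

Finally, at almost every $z\in S_r\cap V$ we have $T_z\cong\mathbb R^k$, so $\Lambda_z$ consists of two isolated points. At almost every such z, the directions just obtained are therefore dense in $\Sigma_z$. Taking limits of lines through z gives all directions at z. Thus $z\in G_k\cap V$. ∎

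## 6. Applications

**Proof of Theorem A.** Theorem B gives a line c with direction v and dual endpoints. By hypothesis, c has rank one. Choose $g_j\in\Gamma$ with $g_j^{\pm1}o\to c(\pm\infty)$. By [Ba, Lemmas III.3.1 and III.3.2], such a sequence consists of rank one isometries for large j.

A group that acts properly on a proper CAT(0) space and contains a rank one isometry is virtually cyclic or acylindrically hyperbolic [Si, Os]. ∎

A point with a CAT(−1) neighbourhood lies in no flat half-plane. So Theorem A contains the theorem of Genevois and Stocker.

**Proof of Corollary C.** Let v be the initial direction of the segment. Geodesics in the patch are determined by their directions, so every line with direction v contains the segment. A flat half-plane bounded by such a line would contain a thin flat rectangle along the segment, inside the patch. This would give a nonzero perpendicular parallel Jacobi field. Hence Theorem A applies. ∎

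For Theorem D we need one more lemma.

**Lemma 6.1.** *Suppose there is $x\in X$ such that $[x,gx]$ is tight whenever $gx\neq x$. Then the duality condition holds.*

*Proof.* Fix $\Delta>\operatorname{diam}(X/\Gamma)$, a line c, and $A\in\mathcal A$. For $T>0$, choose points of $\Gamma x$ within Δ of $c(-2T)$ and $c(2T)$. Parametrise the segment σ between them affinely on $[-2T,2T]$. By convexity, $d(c(t),\sigma(t))\le\Delta$ on this interval.

Since σ is tight, (1) gives
$$\rho_A(\sigma(-2T),\sigma(-T))=\rho_A(\sigma(T),\sigma(2T)).$$
Therefore $s_c(-2T,-T)-s_c(T,2T)\le4\Delta/T$. All values $s_c(a,b)$ with $-T\le a<b\le T$ lie between these two slopes. Letting $T\to\infty$ shows that $s_c$ is constant.

By density of $\mathcal A$, every line is balanced. Apply Lemma 2.2. ∎

**Proof of Theorem D.** Section 5 showed that every direction is the direction of a balanced line. In case 1, every segment starting at x therefore lies on a balanced line, and Lemma 6.1 applies.

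In case 2, every geodesic segment in U lies on a balanced line, for the same reason. Fix A, and define $h:TU\to\mathbb R$ by
$$h(y,v)=|v|\operatorname{Out}_A(v/|v|),\qquad h(y,0)=0.$$
For small v we have $h(y,v)=\rho_A(y,\exp_yv)$. So h is locally Lipschitz.

We claim that h is invariant under parallel transport. Let $(y,v)$, with $v\neq0$, be a point where h is differentiable. Let α and β be its horizontal and vertical derivatives there, viewed as linear forms on $T_yU$.

Put $z_t=\exp_y(tv)$. For a small $t_1>0$, choose $\xi\in A$ realising $\rho_A(y,z_{t_1})$. The function $b_\xi$ is convex and $\rho_A(y,z_t)$ is linear in t. So the same ξ realises $\rho_A(y,z_t)$ for all $0<t\le t_1$.

Near y, consider the function
$$f_t(y')=\rho_A(y',z_t)=h(y',\exp_{y'}^{-1}z_t).$$
The covariant derivative of $y'\mapsto\exp_{y'}^{-1}z_t$ at y is $-\mathrm{Id}+O(t^2)$. By homogeneity of h, the function $f_t$ is differentiable at y, with
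$$df_t=t\alpha-\beta+O(t^2).$$
Moreover, $f_t\ge b_\xi-b_\xi(z_t)$, with equality at y. A convex function touched from above by a differentiable function is differentiable at the point of contact, with the same differential. Hence $df_t=db_\xi$ at y, independently of t. It follows that $\alpha=0$.

Thus the locally Lipschitz function h has zero horizontal derivative almost everywhere. It is therefore constant along the flow of the horizontal lift of any smooth vector field. This proves the claim.

The holonomy hypothesis now gives $h(x,v)=h(x,-v)$. By Lemma 2.1(b), $\operatorname{In}_A(v)=\operatorname{Out}_A(-v)$ for $v\in\Sigma_x$. So $\operatorname{In}_A=\operatorname{Out}_A$ on $\Sigma_x$, and by invariance on every $\Sigma_{gx}$. For $y=gx\neq x$, inequality (1) yields
$$\operatorname{Out}(\overrightarrow{xy})\ge\operatorname{In}(\overrightarrow{yx})=\operatorname{Out}(\overrightarrow{yx})\ge\operatorname{In}(\overrightarrow{xy})=\operatorname{Out}(\overrightarrow{xy}).$$
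Hence $[x,gx]$ is tight, and Lemma 6.1 gives the duality condition.

In both cases, the Closing Lemma follows as in the proof of Theorem A. ∎
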